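\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\begin{document}

\title[Nonlinear space-time resonances in dimension one]{Generic space-time resonances in dimension one: lifespan, effective dynamics and blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study one-dimensional quadratic dispersive systems whose space-time resonances are generic isolated points. Localized data of size $\eps$ give solutions up to time $c\eps^{-4}$. On that time scale the resonant waves converge to a solution of a universal nonlocal Schr\"odinger system with Dirac data. The exponent $4$ is optimal: for resonant Klein--Gordon systems with generic nonlinearities, some complex-valued solutions blow up by time $\eps^{-4-o(1)}$.
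\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Space-time resonances in dimensions two and three}

A quadratic interaction is space-time resonant if it does not oscillate in time and its two inputs have the same group velocity \cite{GMS}. When a system has several dispersion relations, such interactions typically survive a perturbation of its parameters. Germain \cite{G} obtained global solutions in their presence for two Klein--Gordon equations with different speeds in $\R^3$. This was followed by \cite{GM,IP,Deng} in dimension three and by \cite{DIP,DIPP,Zhu} in dimension two. In all these works, small localized solutions are global.

\subsection{The one-dimensional problem}

On the line, much is known when quadratic resonances are absent. For the scalar Klein--Gordon equation, see \cite{MTT,Delort} for localized data and \cite{HIT} for data in Sobolev spaces. Resonances caused by a localized coefficient or by an internal mode are treated in \cite{LLS,DM}. Laillet \cite{La} reached times $\eps^{-4/3+}$ for a model with one dispersive direction and lines of space-time resonances.

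In a translation invariant system, space-time resonances are generically isolated points. Bernicot and Germain \cite{BG} singled out this configuration and computed the wave produced by two \emph{free} waves. It decays only like $t^{-1/4}$, and its $L^2$ norm is unbounded. They proposed this as a first step towards the nonlinear problem. We know of no later work that determines the lifespan or the nonlinear dynamics near such a point. Even with the linear decay rate, the basic energy estimate would stop at time $\eps^{-2}$.

\subsection{The set up}

Consider the finite system
\begin{equation}\label{sys}
\partial_tu_j-ia_j(D)u_j=\sum_{k,l}T_{m_{jkl}}(u_k,u_l),\qquad u(0)=f,
\end{equation}
for complex-valued functions of $(t,x)\in\R^2$. The $a_j$ are real and smooth, with $a_j'$ and $a_j''$ bounded. The symbols $m_{jkl}(\xi_1,\xi_2)=m_{jlk}(\xi_2,\xi_1)$ are smooth and bounded. The indices carry an involution $j\mapsto\bar j$ with $a_{\bar j}(\xi)=-a_j(-\xi)$. Real systems, and nonlinearities containing conjugates, correspond to solutions with $u_{\bar j}=\overline{u_j}$.

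The problem is locally well posed in $H^1$, and $T(f)$ denotes the forward lifespan. We ask: {\bf if $f$ is localized and of size $\eps$, how large is $T(f)$, and what do the resonances do to the solution?}

Under the hypotheses below, the answer is as follows.
\begin{itemize}
\item $T(f)\gtrsim\eps^{-4}$, with no null condition and no conservation law (Theorem \ref{exist}).
\item At times of order $\eps^{-4}$, the resonant waves obey a nonlinear system whose form does not depend on \eqref{sys} (Theorem \ref{limit}).
\item The exponent $4$ cannot be improved (Theorems \ref{growth} and \ref{blow}).
\end{itemize}
The time scale can be guessed from \cite{BG}. On the ray which carries the two resonant inputs, their output has size $\eps^2t^{-1/2}$. It acts back on them as a potential, whose time integral is $\eps^2t^{1/2}$.

\subsection{Resonances and hypotheses}

A \emph{wave} is a pair $P=(j_P,\xi_P)$ of an index and a frequency. We write $a(P)=a_{j_P}(\xi_P)$, and similarly $a'(P)$ (the \emph{slope}), $a''(P)$ and $\widehat g(P)$. Put $Z(P)=(a(P),\xi_P)$ and $\bar P=(\bar j_P,-\xi_P)$, so that $Z(\bar P)=-Z(P)$ and $a'(\bar P)=a'(P)$.

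A \emph{time resonance} $(P_1,P_2\to P_0)$, with $P_1,P_2$ unordered, is a relation $Z(P_1)+Z(P_2)=Z(P_0)$. Equivalently, it is a zero of one of the phases
$$\phi_{jkl}(\xi_1,\xi_2)=a_k(\xi_1)+a_l(\xi_2)-a_j(\xi_1+\xi_2).$$
It is a space-time resonance, or simply a \emph{resonance}, if also $a'(P_1)=a'(P_2)$. Following \cite{G}, we then call $P_1,P_2$ its \emph{sources} and $P_0$ its \emph{outcome}. The conjugate of a resonance is a resonance. Every resonance also gives the time resonances
$$(P_0,\bar P_2\to P_1),\qquad (P_0,\bar P_1\to P_2),$$
which we call its \emph{returns}. They carry the feedback described above.

The following hypotheses are in force in Sections \ref{sec:exist}--\ref{sec:blow} and Appendix \ref{app:multi}. We write $\lambda=\min(\jb{\xi_1},\jb{\xi_2})$.

\medskip\noindent{\bf (H1) Nondegeneracy.} There are finitely many resonances. For each of them, the numbers $a'(P_0)-a'(P_1)$, $a''(P_1)$, $a''(P_2)$ and $a''(P_1)+a''(P_2)$ are nonzero.

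\medskip\noindent{\bf (H2) Separation.} Distinct resonances have no wave in common. If $(P_1,P_2\to P_0)$ is a resonance and $(P_0,P\to R)$ is a time resonance other than its returns, then $P$ is neither a source nor an outcome, $R$ is not a source, and $a'(P)\ne a'(P_1)$.

\medskip\noindent{\bf (H3) Uniformity.} There are $A>0$ and $0<\gamma\le\frac12$ such that, for all indices:
\begin{itemize}
\item[(a)] $\liminf_{|\eta|\to\infty}|\phi_{jkl}(\xi,\eta)|>0$ if $(k,\xi)$ is an outcome;
\item[(b)] $|\phi_{jkl}|+|a_k'(\xi_1)-a_l'(\xi_2)|\gtrsim\lambda^{-A}$ outside any fixed neighborhood of the resonances;
\item[(c)] uniformly in $\tau,\xi\in\R$, $L\ge1$ and $0<h<1$,
$$\big|\{|\xi_1|,|\xi_2|\le L:\ |a_k(\xi_1)+a_l(\xi_2)+a_n(\xi-\xi_1-\xi_2)-\tau|\le h\}\big|\lesssim L^Ah^{\frac12+\gamma}.$$
\end{itemize}

Hypothesis (H1) describes the transverse configuration of \cite{BG}. Hypothesis (H2), in the spirit of the separation condition of \cite{G}, excludes accidental coincidences. Parts (a) and (b) of (H3) concern only large frequencies, and (c) excludes totally degenerate cubic phases. Curves of time resonances are allowed, and so are cubic space-time resonances.

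\subsection{Klein--Gordon systems}

Our main example is
\begin{equation}\label{KG}
(\partial_t^2-c_j^2\partial_x^2+\mathsf m_j^2)\varphi_j=\mathcal Q_j(\varphi,\partial\varphi),\qquad c_j,\mathsf m_j>0,
\end{equation}
where the $\mathcal Q_j$ are homogeneous quadratic polynomials. It takes the form \eqref{sys} with
$$a_{\pm j}(\xi)=\pm(\mathsf m_j^2+c_j^2\xi^2)^{1/2},\qquad u_{\pm j}=(\partial_t+ia_{\pm j}(D))\varphi_j.$$
For these systems, (H3)(b) and (H3)(c) follow from (H1). For the two-speed system of \cite{G}, which models the Euler--Maxwell equations, all the hypotheses hold for all but finitely many ratios of the speeds.

For instance, for all but finitely many $c\in(0,1)$, consider
\begin{equation}\label{ex}
(\partial_t^2-\partial_x^2+1)\varphi_1=\varphi_1^2+\varphi_2^2,\qquad
(\partial_t^2-c^2\partial_x^2+1)\varphi_2=2\varphi_1\varphi_2.
\end{equation}
Our results show that the shortest lifespan among smooth, localized, complex data of size $\eps$ is $\eps^{-4+o(1)}$.

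\subsection{Organization of the article}

\begin{itemize}
\item \emph{Section \ref{sec:exist}} proves the lower bound on the lifespan.
\item \emph{Section \ref{sec:limit}} derives the effective system.
\item \emph{Section \ref{sec:blow}} uses that system to prove growth and blow-up.
\item \emph{Appendix \ref{app:multi}} contains the multilinear estimates near a resonance.
\item \emph{Appendix \ref{app:KG}} checks the hypotheses for Klein--Gordon systems.
\end{itemize}

\subsection{Notations}

\begin{itemize}
\item $\jb x=\sqrt{1+x^2}$. Fourier transforms are normalized by $f(x)=\int e^{ix\xi}\widehat f\,d\xi$ and $U(t,x)=\iint e^{i(t\tau+x\xi)}\widetilde U\,d\tau\,d\xi$. We write $Z=(\tau,\xi)$.
\item $T_m(f,g)$ has Fourier transform $\int m(\xi-\eta,\eta)\widehat f(\xi-\eta)\widehat g(\eta)\,d\eta$.
\item For an integer $K$, $\|g\|_K=\max_j\|\jb\xi^K\widehat g_j\|_{L^\infty}$. This is $\lesssim\|g\|_{W^{K,1}}$.
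\item Given the small parameters $h,\kappa$ below, $F\lessapprox G$ means $F\lesssim h^{-C\kappa}G$ for an absolute constant $C$.
\end{itemize}

\section{Existence up to time $\eps^{-4}$}\label{sec:exist}

\subsection{Main result}

\begin{thm}\label{exist}
There are $K$, $\delta>0$ and $\eps_0>0$ such that $T(\eps g)>\eps^{-4}$ whenever $\|g\|_K\le\delta$ and $0<\eps\le\eps_0$. In particular, $T(f)\gtrsim\|f\|_{W^{K,1}}^{-4}$ for small $f$.
\end{thm}

\begin{rem}
The proof does not use pointwise decay. It works with Fourier--Lebesgue variants of Bourgain's spaces, as in \cite{Gr}, and a version of the normal form of \cite{Sh}. The returns are exactly critical at time $\eps^{-4}$, and they contain a Hilbert transform in frequency. To avoid a logarithmic loss, we replace $L^\infty$ by $L^p$ near the sources.
\end{rem}

\subsection{Decomposition of the solution}

Put $h=\eps^4$. We choose, in this order: $K$ large depending on $A$; $\kappa>0$ small depending on $\gamma$; $p<\infty$ large depending on $\kappa$; $\rho>0$ small; and $\rho_1>0$ small depending on $\rho$. Implicit constants never depend on $h$.

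Fix $\theta\in C_c^\infty(\R)$ with $\theta(t)=e^t$ on $[0,1]$. It suffices to find $U\in L^2_tH^1_x(\R^2)$ such that
\begin{equation}\label{damped}
(\partial_t+h-ia_j(D))U_j=\eps\,\delta_0(t)g_j+\theta(ht)\sum_{k,l}T_{m_{jkl}}(U_k,U_l).
\end{equation}
Indeed, the nonlinearity then lies in $L^1_tH^1_x$, so $U$ is continuous in $H^1$ except for a jump at $t=0$. Since the damped flow grows backwards in time, $U$ vanishes for large negative $t$, and hence for all $t<0$ by uniqueness. Thus $u=e^{ht}U$ solves \eqref{sys} on $[0,1/h]$.

With $F_j=\jb\xi^K\widetilde U_j$ and the modulation $\sigma_j=\tau-a_j(\xi)$, equation \eqref{damped} becomes
\begin{equation}\label{F}
(h+i\sigma_j)F_j=h^{1/4}N^0_j+Q_j(F,F),\qquad N^0_j=\tfrac1{2\pi}\jb\xi^K\widehat g_j,
\end{equation}
where
$$Q_j(F,F')(Z)=\sum_{k,l}\int_{Z_1+Z_2=Z}m_{jkl}\,\omega^K\,\Theta F_k(Z_1)F'_l(Z_2),\qquad \omega=\frac{\jb{\xi_1+\xi_2}}{\jb{\xi_1}\jb{\xi_2}}\le\frac2\lambda .$$
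Here $\Theta$ is convolution in $\tau$ with $h^{-1}\widehat\theta(\tau/h)$. It can be moved to the second input as long as all cut-offs depend only on $(\xi_1,\xi_2)$. We omit the index of $\sigma$ when it is that of the component under consideration.

\step{The norm.} Let
$$\|N\|_Y=\big\|\jb\sigma^{-\kappa}\jb s^{-2/p}N(\sigma,s)\big\|_{L^p(\R^2)} .$$
The \emph{strip} of a source $P$ is the set $|\xi-\xi_P|\le\rho$ in the component $j=j_P$. Given $N=(N_j)$, put
$$N_P(\sigma,s)=N_j(a_j(\xi)+h\sigma,\xi)\,\mathbf 1_{|s|\le\rho h^{-1/2}},\qquad \xi=\xi_P+h^{1/2}s,$$
and
$$\|N\|_X=\sum_{P\text{ source}}\|N_P\|_Y+\big\|\jb{\sigma/h}^{-\kappa}N\big\|_{L^\infty(\text{outside the strips})}.$$
Since $p\kappa>1$, we have $\|N\|_X\lesssim\|N\|_{L^\infty}$.

\step{Splitting of $Q$.} We write $Q=Q^{res}+Q^{ret}+Q^{tr}+Q^b+Q^m$, with cut-offs symmetric in the two inputs.
\begin{itemize}
\item $Q^{res}$ keeps the indices of a resonance and inputs in the strips of its sources.
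\item $Q^{ret}$ keeps the indices of a return. It has a smooth cut-off in $(\xi_1,\xi_2)$, equal to $1$ within $\rho/4$ of the return and supported within $\rho/2$ of it.
\item What remains goes to $Q^{tr}$ if $|\phi|\le\rho_1\lambda^{-A}$. Otherwise it goes to $Q^b$ if $|\sigma_j(Z)|\ge|\phi|/2$, and to $Q^m$ if not.
\end{itemize}
By (H3)(b) and (H1),
\begin{equation}\label{transv}
|a_k'(\xi_1)-a_l'(\xi_2)|\gtrsim\lambda^{-A}\qquad\text{in $Q^{tr}$ and in $Q^{ret}$.}
\end{equation}
Since $\sigma_j(Z)=\sigma_k(Z_1)+\sigma_l(Z_2)+\phi$, one input of $Q^m$ has modulation $\gtrsim\lambda^{-A}$ in absolute value.

\step{The ansatz.} For $N\in X$, let $F^s$ and $F^r$ be the parts of $h^{1/4}N/(h+i\sigma)$ inside and outside the strips. Define
$$F^o=\frac{Q^{res}(F^s,F^s)}{h+i\sigma},\qquad W=F^s+F^r+F^o,\qquad F^b=\frac{Q^b(W,W)}{h+i\sigma}.$$
The function $F^o$ lives within $2\rho$ of the outcome frequencies. No outcome is a source, so $Q^{res}(W,W)=Q^{res}(F^s,F^s)$. Hence $F=W+F^b$ solves \eqref{F} provided that
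\begin{equation}\label{fix}
N=N^0+\mathcal P(N),
\end{equation}
where
$$h^{1/4}\mathcal P(N)=(Q^{ret}+Q^{tr}+Q^m)(W,W)+2Q(W,F^b)+Q(F^b,F^b).$$
The map $\mathcal P$ is a sum of multilinear maps of degrees between $2$ and $8$.

\begin{prop}\label{key}
We have $\mathcal P=\mathcal P^{ret}+\mathcal P^{tr}+\mathcal P^{err}$, where:
\begin{itemize}
\item $\mathcal P^{ret}(N)=2h^{-1/4}Q^{ret}(F^o,F^s)$ is trilinear, with norm $O(1)$ on $X$;
\item $\mathcal P^{tr}$ is trilinear, with norm $O(1)$, and its values vanish on the strips;
\item the multilinear maps in $\mathcal P^{err}$ have norms $O(h^{\gamma/4})$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{exist}]
We have $\|N^0\|_X\lesssim\delta$. By Proposition \ref{key}, the right side of \eqref{fix} is a contraction on a ball of radius $C\delta$ in $X$. The resulting $U$ lies in $L^2_tH^1_x$ by Lemma \ref{major} below.
\end{proof}

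\subsection{Pointwise bounds}

Near a resonance $(P_1,P_2\to P_0)$, let $b(\xi)$ be the critical value of $\eta\mapsto a_{j_{P_1}}(\eta)+a_{j_{P_2}}(\xi-\eta)$, and put $q=\tau-b(\xi)$. Then $b(\xi_{P_0})=a(P_0)$ and $b'(\xi_{P_0})=a'(P_1)\ne a'(P_0)$. So $(\sigma,q)$ are coordinates on the corresponding part of the support of $F^o$, with Jacobian $\sim1$.

We use the majorants
$$r(\sigma)=h^{-1}\jb{\sigma/h}^{-1-\kappa},\qquad G=h^{1/4}r(\sigma),\qquad \Pi=r(\sigma)\jb{q/h}^{-1/2}\mathbf 1_{|q|\le h^{1/2}} .$$
There is one $G$ for each index. There is one $\Pi$ for each outcome, restricted to $|\xi-\xi_{P_0}|\le2\rho$. Note that
$$\|r\|_{L^1}\lesssim1,\qquad r*r\lesssim r,\qquad\|\Pi\|_{L^1}\lesssim h^{3/4}.$$
Let $B(Z)$ be the sum of $\int_{Z_1+Z_2=Z}\omega^{K-A}H_1H_2$ over all choices of $H_1,H_2$ among the $G$ and $\Pi$. Finally, put $\|E\|_*=\sup_{\xi_*}\|E\|_{L^2(\R\times[\xi_*,\xi_*+1])}$, and call $E$ \emph{negligible} if $\|E\|_*\lesssim h^5$.

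From now on $\|N\|_X\le1$. All the estimates hold equally when different functions $N$ occupy different slots.

\begin{lem}\label{major}
We have $\|W\|_*\lesssim h^{-1}$, $\|F^b\|_*\lesssim h^{-3}$, and
\begin{equation}\label{Fo}
|F^r|\lesssim h^{-3/4}\jb{\sigma/h}^{\kappa-1},\qquad |F^o|\lesssim h^{-1}\jb{\sigma/h}^{\kappa-1}\jb{q/h}^{5\kappa-\frac12}.
\end{equation}
Up to negligible functions,
\begin{equation}\label{maj}
|F^s|+|F^r|\lessapprox G,\qquad |F^o|\lessapprox G+\Pi,\qquad |F^b|+|F^o|\mathbf 1_{|\sigma|\gtrsim1}\lessapprox B .
\end{equation}
The same holds for $\Theta F^s,\Theta F^r,\Theta F^o,\Theta F^b$.
\end{lem}

\begin{proof}
The first bound in \eqref{Fo} is the definition of $X$. The second is Lemma \ref{fold}.

On a strip, put $n=\jb\sigma^{-\kappa}\jb s^{-2/p}N_P$, so that $\|n\|_{L^p}\le1$. The part of $n$ exceeding $h^{-\kappa}$ has $L^2$ norm at most $h^{\kappa(p-2)/2}$, and contributes $O(h^{10})$ to $\|F^s\|_*$. The rest of $F^s$ is $\lessapprox h^{-3/4}\jb{\sigma/h}^{\kappa-1}$. In this bound and in \eqref{Fo}, the region $|\sigma|>h^{-30}$ also contributes $O(h^{10})$. Elsewhere $\jb{\sigma/h}^\kappa$ and $\jb{q/h}^\kappa$ are $\lessapprox1$. This gives the first two bounds in \eqref{maj}, with errors $O(h^{10})$, and the bound on $\|W\|_*$.

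By Cauchy--Schwarz and $\omega\lesssim1/\lambda$, every piece $Q^\bullet$ of $Q$ satisfies
\begin{equation}\label{crude}
\|Q^\bullet(F,F')\|_{L^\infty}\lesssim\|F\|_*\|F'\|_* .
\end{equation}
Also $\|(h+i\sigma)^{-1}\|_*\lesssim h^{-1/2}$. This bounds $\|F^b\|_*$, and shows that the errors above contribute negligibly to $F^b$ and $F^o$. The last bound in \eqref{maj} follows, because $|\sigma|^{-1}\lesssim\lambda^A\lesssim\omega^{-A}$ in the terms concerned. The statement on $\Theta$ follows from the rapid decay of $\widehat\theta$.
\end{proof}

\begin{lem}\label{cubic}
Let $n\in\{3,4\}$, and let each $H_i$ be a $G$ or a $\Pi$. Uniformly in $Z$,
$$\int_{Z_1+\dots+Z_n=Z}\Big(\frac{\jb\xi}{\jb{\xi_1}\cdots\jb{\xi_n}}\Big)^{K-A}\prod_iH_i(Z_i)\lesssim h^{\frac14+\frac\gamma2}.$$
\end{lem}

\begin{proof}
The weight is $\lesssim\prod\jb{\xi_i}^{A-K}$, with the largest frequency omitted from the product. The case $n=4$ follows from the case $n=3$ by integrating the factor of lowest frequency last. So let $n=3$.

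If all three factors are $G$, integrate in the $\tau_i$ using $r*r*r\lesssim r$, and apply (H3)(c) dyadically in the two lowest frequencies. The result is $h^{3/4}h^{-1}h^{1/2+\gamma}=h^{1/4+\gamma}$.

If at least two factors are $\Pi$, the integral is $\lesssim h^{3/4}h^{3/4}\|r\|_{L^\infty}=h^{1/2}$.

If exactly one factor is $\Pi$, write $\Pi\le h^{-\gamma/2}G+\Pi'$, where $\Pi'=\Pi\,\mathbf 1_{|q|\le h^{1/2+\gamma}}$. The first term is covered by the first case. For the second, $\|\Pi'\|_{L^1}\lesssim h^{3/4+\gamma/2}$, while the weighted convolution of two factors $G$ is $\lesssim h^{1/2}h^{-1}$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

A term of $h^{1/4}\mathcal P$ which is $\lessapprox h^{1/4+\gamma/2}$ in $L^\infty$ can be placed in $\mathcal P^{err}$. We call it an \emph{error}. By \eqref{crude}, a term with a negligible input is an error. By Lemma \ref{cubic}, so is a term with one input $\lessapprox B$ and the other $\lessapprox G+\Pi+B$. In particular, $Q(W,F^b)$ and $Q(F^b,F^b)$ are errors.

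\step{Step 1: the term $Q^m$.} Consider the input with large modulation. If it is $F^o$, then $\lambda\lesssim1$, so this input is $\lessapprox B$ and the term is an error. Otherwise this input is $\lessapprox h^{1/4}\lambda^A$. The other input has integral $\lessapprox h^{1/4}$ on each set $\R\times[\xi_*,\xi_*+1]$. The term is therefore $\lessapprox h^{1/2}$.

\step{Step 2: two transverse inputs of type $G$.} Fix $Z$ and a dyadic value of $\lambda$. The relevant $\xi_1$ are covered by $O(\lambda^{A+1})$ intervals of length $c\lambda^{-A}$. On each interval meeting the region \eqref{transv}, the function $a_k(\xi_1)+a_l(\xi-\xi_1)$ has derivative of size $\gtrsim\lambda^{-A}$. Hence
$$\int_{\eqref{transv}}\omega^KG(Z_1)G(Z-Z_1)\,dZ_1\lesssim h^{1/2}\sum_\lambda\lambda^{2A+1-K}\lesssim h^{1/2}.$$
So all the terms of $Q^{tr}$ and $Q^{ret}$ without an input $F^o$ are errors.

\step{Step 3: the outcomes in $Q^{tr}$.} By (H2), the phases do not vanish near a pair of outcomes. Thus only one input is $F^o$. Suppose that it has frequency $\xi_1$, near the outcome of $(P_1,P_2\to P_0)$. Where $|\xi_1-\xi_{P_0}|>\rho_1$, we have $|\sigma|+|q|\gtrsim1$, so $|F^o|\lessapprox G+B$ and we get errors. Define $h^{1/4}\mathcal P^{tr}$ to be the contribution of $|\xi_1-\xi_{P_0}|\le\rho_1$.

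The returns are isolated zeros of $\phi(\xi_{P_0},\cdot)$, since $a''(P_1)+a''(P_2)\ne0$. By (H3)(a), the other zeros form a compact set. At each of them, (H2) says that neither the second input $P$ nor the output is a source, and that $a'(P)\ne a'(P_1)$. Also $a'(P)\ne a'(P_0)$, since $P_0$ is not a source.

In $\mathcal P^{tr}$ we have $|\phi(\xi_{P_0},\xi_2)|\lesssim\rho_1$, and a neighborhood of the returns has been removed. If $\rho$ and then $\rho_1$ are small, the second input is therefore $F^r$, and the output lies outside the strips. Moreover, for fixed $Z$, any two of
$$x_1=\sigma(Z_1)/h,\qquad x_2=\sigma(Z-Z_1)/h,\qquad x_3=q(Z_1)/h$$
are coordinates on the domain of integration, with Jacobian $\sim h^{-2}$. By \eqref{Fo} and the weighted arithmetic-geometric mean inequality,
\begin{align*}
|\mathcal P^{tr}(N)|&\lesssim h^{-2}\int\jb{x_1}^{\kappa-1}\jb{x_2}^{\kappa-1}\jb{x_3}^{-1/3}\,dZ_1\\
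&\lesssim h^{-2}\sum_{i<j}\int(\jb{x_i}\jb{x_j})^{\kappa-7/6}\,dZ_1\lesssim1 .
\end{align*}

\step{Step 4: the returns.} Only $\mathcal P^{ret}$ remains, and it is supported in the strips. For the return $(P_0,\bar P_2\to P_1)$, move both operators $\Theta$ onto factors $F^s$. After rescaling, $\Theta$ is convolution in $\sigma$ with $\widehat\theta$. It is independent of $h$ and bounded on $(1+i\sigma)^{-1}Y$. Apart from these two operators, $\mathcal P^{ret}(N)_{P_1}$ is the expression $\mathcal T_h(N_{P_1},N_{P_2},N_{\bar P_2})$ of \eqref{Th}. It is bounded in $Y$ by Proposition \ref{return}. \qed

\section{Effective dynamics}\label{sec:limit}

\subsection{Main result}

For a time resonance, let $\mu(P,P'\to R)=2m_{j_Rj_Pj_{P'}}(\xi_P,\xi_{P'})$, with the factor $2$ omitted if $P=P'$. Each source $P$ belongs to a unique resonance $(P,P'\to P_0)$. Put
$$\mu_P=\mu(P,P'\to P_0)\,\mu(P_0,\bar P'\to P),\qquad \nu_P=a'(P_0)-a'(P).$$
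The effective system has one unknown for each source:
\begin{equation}\label{eff}
\left\{\begin{aligned}
&\partial_tV_P+\tfrac i2a''(P)\partial_x^2V_P=\mu_P\,V_{\bar P'}\int_0^\infty(V_PV_{P'})(t,x+\nu_Pz)\,dz,\\
&V_P(0)=2\pi\,\widehat g(P)\,\delta_0 .
\end{aligned}\right.
\end{equation}

We first give it a meaning. Let $\mathcal X_P$ be the space of $V$ such that
$$(1+i\sigma)\widetilde V(\sigma+\tfrac12a''(P)s^2,s)\in Y,$$
and write $\mathcal I(V_P,V_{P'})$ for the integral in \eqref{eff}. By Proposition \ref{return}, the map $(V_1,V_2,V_3)\mapsto V_3\,\mathcal I(V_1,V_2)$ extends continuously from Schwartz functions to $\mathcal X_P\times\mathcal X_{P'}\times\mathcal X_{\bar P'}$. Taking a test function for $V_3$ shows that $\mathcal I$ also extends continuously, with values in $\mathcal D'$.

By density, both extensions commute with multiplication by test functions of $t$, and are covariant under the dilations $(t,x)\mapsto(L^2t,Lx)$. Thus \eqref{eff} makes sense on $\{t<1\}$ for distributions which vanish for $t<0$ and belong to $\mathcal X_P$ locally in time. The datum enters as the source term $\delta_0(t)V_P(0)$.

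\begin{thm}\label{limit}
Let $\|g\|_K\le\delta$, with $\delta$ small and $\widehat g$ continuous. Let $u$ solve \eqref{sys} with datum $\eps g$. For each source $P$, define $V_P^\eps$ by
$$u_{j_P}(t,x)=\eps^3e^{i(a(P)t+\xi_Px)}\,V_P^\eps\big(\eps^4t,\ \eps^2(x+a'(P)t)\big).$$
Then there is a solution $(V_P)$ of \eqref{eff} such that, as $\eps\to0$,
$$\widehat{V_P^\eps}\to\widehat{V_P}\quad\text{in }L^2([0,1]\times[-L,L])\ \text{ for every }L.$$
If $g$ is replaced by $\zeta g$, both sides are holomorphic in $|\zeta|<2$, and their Taylor coefficients converge in the same sense.
\end{thm}

\begin{proof}
Let $N^h$ solve \eqref{fix}, and retain only its components $N^h_P\in Y$. By Proposition \ref{key}, they satisfy
$$N^h=N^{0,h}+\mathcal P_h^{ret}(N^h)+O(h^{\gamma/4}).$$
By dominated convergence, $N_P^{0,h}$ tends in $Y$ to the constant $N_P^{0,0}=\frac1{2\pi}\jb{\xi_P}^K\widehat g(P)$. By Proposition \ref{return}, the uniformly bounded trilinear maps $\mathcal P^{ret}_h$ converge strongly to a map $\mathcal P_0^{ret}$. Let $N$ be the small solution of $N=N^{0,0}+\mathcal P_0^{ret}(N)$. Then
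$$\|N^h-N\|\le C\delta^2\|N^h-N\|+\|\mathcal P_h^{ret}(N)-\mathcal P_0^{ret}(N)\|+o(1),$$
so $N^h_P\to N_P$ in $Y$.

Near the source $P$, the space-time transform of $e^{-t}V_P^\eps$, extended in time by means of $U$, is $h^{3/4}\jb\xi^{-K}(F^s+F^b)$. The part coming from $F^s$ converges in $L^2(\R\times[-L,L])$ to $\jb{\xi_P}^{-K}N_P/(1+i\sigma)$. By Young's inequality, $\|B\|_{L^\infty_\xi L^2_\tau}\lesssim1$, so the part coming from $F^b$ has norm $\lessapprox h^{1/4}$ after rescaling. This proves the convergence, and shows that the limit vanishes for $t<0$.

The symbol in \eqref{Th} satisfies $\mathfrak m(0)=\mu_P\jb{\xi_{P'}}^{-2K}$. Since $\theta(t)=e^t$ on $[0,1]$, the equation for $N$ is exactly \eqref{eff} on $\{t<1\}$. Finally, the fixed points are holomorphic and uniformly bounded in $\zeta$, so Cauchy's formula gives the last statement.
\end{proof}

\subsection{The effective dynamics is nonlinear}

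Write $V_P^{(n)}$ for the coefficient of $\zeta^n$ in $V_P$, and let $S=(0,1)\times\R$.

\begin{prop}\label{nonpoly}
Suppose that $\mu_P\ne0$, and that $\widehat g$ does not vanish at $P$, $P'$, $\bar P'$. Then $V_P^{(3)}\ne0$ on $S$. Moreover, at least one of $V_P$, $V_{P'}$, $V_{\bar P'}$ has infinitely many Taylor coefficients that are nonzero on $S$.
\end{prop}

\begin{rem}
Dilating a solution of \eqref{eff} amounts to changing $\zeta$. So the first statement implies that $V_P$ is not the free solution. Near the resonant frequencies, the linear approximation therefore fails at leading order at time $\eps^{-4}$. This applies in particular to real solutions of Hamiltonian systems such as \eqref{ex}.
\end{rem}

\begin{proof}
\step{Step 1: products of smooth functions.} Suppose that the inputs $V_1,V_2,V_3$ are smooth on $S$. After localizing in time, mollify them and then truncate them. This gives test functions converging to $V_i$ both in the relevant space $\mathcal X$ and in $C^\infty(S)$. It follows that, on $S$, the extended trilinear map is the ordinary product of $V_3$ with the distribution $\mathcal I(V_1,V_2)$, and that
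\begin{equation}\label{dI}
-\nu_P\,\partial_x\mathcal I(V_1,V_2)=V_1V_2 .
\end{equation}

\step{Step 2: analyticity.} We claim that every $V^{(n)}$ is homogeneous of degree $(n-3)/2$ under the dilations above, and real-analytic on $S$. This holds for $V^{(1)}$, a multiple of the Schr\"odinger kernel.

For $n>1$, $V^{(n)}$ is the unique solution, vanishing for $t<0$, of a linear Schr\"odinger equation whose source is built from earlier coefficients. Homogeneity follows by covariance. Each $\mathcal I$ occurring in the source is also homogeneous, so on $S$ it is a power of $t$ times a distribution in $x/\sqrt t$. By \eqref{dI} it is analytic. Hence the source is analytic. Now $V^{(n)}=t^{(n-3)/4}v(x/\sqrt t)$, where $v$ solves a second order linear ODE with constant nonzero leading coefficient, polynomial lower coefficients and analytic right side. So $v$ is analytic.

\step{Step 3: the top coefficients.} By analyticity and \eqref{dI}, $V_3\,\mathcal I(V_1,V_2)\ne0$ whenever $V_1,V_2,V_3$ are nonzero Taylor coefficients of $V_P,V_{P'},V_{\bar P'}$. Taking the first coefficients gives $V_P^{(3)}\ne0$. If the three functions were polynomials in $\zeta$, of degrees $d_1,d_2,d_3\ge1$, the right side of \eqref{eff} would have degree exactly $d_1+d_2+d_3$. The left side has degree at most $d_1$, a contradiction.
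\end{proof}

\section{Growth and blow-up}\label{sec:blow}

\subsection{Main results}

The first result applies to every system with a nontrivial feedback.

\begin{thm}\label{growth}
Let $P$ and $g$ be as in Proposition \ref{nonpoly}, and let $\beta,M>0$. For every small $\eps$ there is $\zeta\in\C$, $|\zeta|\le\eps$, such that either $T(\zeta g)\le\eps^{-4-\beta}$, or the solution $u^\zeta$ with datum $\zeta g$ satisfies
$$\sup_{0\le t\le\eps^{-4-\beta}}\|u^\zeta(t)\|_{L^\infty}\ge\eps^{-M}.$$
\end{thm}

For Klein--Gordon systems this growth leads to actual singularities. For an integer $M\ge K$, put
$$T_M(\eps)=\inf\big\{T(f):\ \|\jb x^Mf\|_{H^M}\le\eps\big\}.$$

\begin{thm}\label{blow}
Suppose that \eqref{KG} satisfies (H1)--(H3), and that $\mu_P\ne0$ for some source $P$. Suppose that $\mathcal Q=\mathcal Q(\varphi)$ contains no derivatives and has no complex zero other than $0$. Then for all $M\ge K$ and $\beta>0$, and all small $\eps$,
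$$c\,\eps^{-4}\le T_M(\eps)\le\eps^{-4-\beta}.$$
\end{thm}

\begin{rem}
\begin{enumerate}
\item If the speeds and masses satisfy (H1)--(H3) and produce at least one resonance, the other assumptions hold for all $\mathcal Q(\varphi)$ outside a proper algebraic set. They hold for \eqref{ex}, by Appendix \ref{app:KG}.
\item Complex values are essential for a statement of this generality. Small real solutions of \eqref{ex} are global, by conservation of energy. Taking real and imaginary parts gives real systems, with twice as many components, which blow up.
\item We do not know whether the factor $\eps^{-\beta}$ can be replaced by a constant. We also do not treat quasilinear systems, or the behavior of real solutions for $t\gg\eps^{-4}$.
\end{enumerate}
\end{rem}

Both proofs use the standard fact that the flow map at time $t$ is holomorphic on the open set $\{f\in H^1:T(f)>t\}$. Detecting instability through the Taylor coefficients of the flow is familiar from ill-posedness theory \cite{BT}. Here we need coefficients of arbitrarily high order.

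\subsection{Proof of Theorem \ref{growth}}

Suppose that the conclusion fails along a sequence $\eps\to0$. Put $\eps_1=\eps^{1+\beta/4}$, so that $\eps_1^{-4}=\eps^{-4-\beta}$. By Cauchy's inequality, the coefficient of $\zeta^n$ in $u^\zeta$ is bounded by $\eps^{-M-n}$ on $[0,\eps_1^{-4}]\times\R$. For every source $R$, the $n$th Taylor coefficient of $V_R^{\eps_1}$ is then bounded on $S$ by
$$\eps_1^{n-3}\eps^{-M-n}=\eps^{(n-3)\beta/4-M-3}.$$
This tends to $0$ for all large $n$. By Theorem \ref{limit}, $V_R^{(n)}=0$ on $S$ for all these $n$, which contradicts Proposition \ref{nonpoly}. \qed

\subsection{Proof of Theorem \ref{blow}}

The lower bound is Theorem \ref{exist}. For the upper bound we show that, if all small data give long-lived solutions, then solutions with analytic data obey a universal bound.

\step{Step 1: a universal bound.} Let $\Psi(z,y)$ be holomorphic in $|z|,|y|<1$ and solve \eqref{KG}, with $(z,y)$ in place of $(t,x)$. We use a doubling argument of the kind found in \cite{PQS}. Put $d=\frac12-\max(|z|,|y|)$, and let $w_0$ maximize $d^2|\Psi|$ on $\{d\ge0\}$. We may assume that $d_0=d(w_0)>0$. On the bidisc of radius $d_0/2$ around $w_0$ we have $|\Psi|\le4|\Psi(w_0)|$. The assumption on $\mathcal Q$, the equation and Cauchy's inequalities give
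$$|\Psi(w_0)|^2\lesssim|\mathcal Q(\Psi(w_0))|\lesssim d_0^{-2}|\Psi(w_0)|.$$
Hence $d^2|\Psi|\lesssim1$. So $\Psi$ and its first two derivatives are bounded at $0$ by a constant depending only on the system.

\step{Step 2: complex translates of the data.} Choose $g$ as in Proposition \ref{nonpoly}, with $\widehat g\in C_c^\infty$, and choose $L$ with $|a_j(\xi)|\le L\jb\xi$. On functions holomorphic in $|z|<1$, consider the norm
$$\sup_{|z|<1}\ \sum_{k\le M}\big\|e^{(2+L(1-|z|))\jb\xi}\,\partial_\xi^k\widehat u(z,\xi)\big\|_{L^1_\xi\cap L^2_\xi}.$$
The weight is submultiplicative. The derivatives of the $a_j$ and of the symbols are bounded. For $z'\in[0,z]$, we have $|e^{i(z-z')a_j}|\le e^{L(|z|-|z'|)\jb\xi}$. Thus Duhamel's formula along $[0,z]$ defines a bounded bilinear map for this norm.

For small $\zeta$, the contraction principle therefore extends $u^\zeta$ to complex times $|z|<1$, with norm $O(|\zeta|)$. The data
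$$f_{z,y}=u^\zeta(z,\cdot+y),\qquad |z|,|y|<1,$$
depend holomorphically on $(z,y)\in\C^2$, and $\|\jb x^Mf_{z,y}\|_{H^M}\le C|\zeta|$.

\step{Step 3: conclusion.} Suppose that $T_M(\eps)>\eps^{-4-\beta}$. Let $|\zeta|\le\eps/C$, $0\le t\le\eps^{-4-\beta}$ and $x\in\R$. Let $\Psi(z,y)$ be the value at $(t,x)$ of the solution $\varphi$ of \eqref{KG} with datum $f_{z,y}$. This function is defined and holomorphic on the unit bidisc. For real $z\ge0$ and real $y$, it equals $\varphi^\zeta(t+z,x+y)$. By the identity theorem, it solves \eqref{KG} on the whole bidisc.

By Step 1, $\varphi^\zeta$ and its first two derivatives are $O(1)$ on $[0,\eps^{-4-\beta}]\times\R$. Since $a_j(D)^2$ is a differential operator and $a_j(D)^{-1}$ has an integrable kernel, $u^\zeta$ is $O(1)$ there as well. For small $\eps$ this contradicts Theorem \ref{growth}, applied with $\eps/C$ and $\beta/2$. \qed

\appendix

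\section{Multilinear estimates near a resonance}\label{app:multi}

\subsection{Rescaled variables}

Fix a resonance $(P_1,P_2\to P_0)$. Put $P_3=\bar P_2$, $P_4=P_1$, $v=a'(P_1)$ and $\nu=a'(P_0)-v$. Near $P_i$ we use coordinates $(\tau_i,s_i)$ defined by
$$Z=Z(P_i)+(h\tau_i+vh^{1/2}s_i,\ h^{1/2}s_i).$$
In this appendix $\sigma_i$ and $q$ denote the former quantities divided by $h$. Thus
$$\sigma_i=\tau_i-\alpha_i(s_i),\qquad \alpha_i(s)=h^{-1}\big[a_{j_{P_i}}(\xi_{P_i}+h^{1/2}s)-a(P_i)-vh^{1/2}s\big].$$
All frequencies below satisfy $|s|\le C\rho h^{-1/2}$, with $C$ independent of $\rho$. In this range $\alpha_3(s)=-\alpha_2(-s)$, all the $\alpha_i''$ are bounded, and
\begin{equation}\label{slopes}
h^{1/2}\alpha_0'=\nu+O(\rho),\qquad |\alpha_i'(s)|\lesssim|s|\quad(i\ge1).
\end{equation}
The variables are linked by
$$(\tau_0,s_0)=(\tau_1+\tau_2,s_1+s_2),\qquad(\tau_4,s_4)=(\tau_0+\tau_3,s_0+s_3).$$

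By (H1), the function $s\mapsto\alpha_1(s)+\alpha_2(s_0-s)$ has a nondegenerate critical point $s_*(s_0)$, with $s_*(0)=0$ and $|s_*'|\sim1$. Let $\psi(s)$ be this function minus its critical value. Then $|\psi''|\sim1$, $|\psi(s)|\sim|s-s_*|^2$, and
\begin{equation}\label{ident}
\sigma_1+\sigma_2=q-\psi(s_1),\qquad\sigma_4-\sigma_3=q-\psi(s_4),\qquad h^{1/2}|\sigma_0-q|\sim|s_0| .
\end{equation}

Given $N_1,N_2,N_3\in Y$, put
$$\mathsf F_i(\tau_i,s_i)=\frac{N_i(\sigma_i,s_i)}{1+i\sigma_i}\,\mathbf 1_{|s_i|\le\rho h^{-1/2}} .$$
In Section \ref{sec:exist} we have $F^s=h^{-3/4}\mathsf F$ and $dZ=h^{3/2}d\tau\,ds$. So, apart from symbols and $\Theta$, $F^o$ equals $h^{-1}(1+i\sigma_0)^{-1}\mathsf F_1*\mathsf F_2$. The return term is
\begin{equation}\label{Th}
\mathcal T_h(N_1,N_2,N_3)(\sigma_4,s_4)=\int\frac{\mathfrak m\big(h^{1/2}(s_1,s_2,s_3)\big)}{h^{1/2}+iy}\,\mathsf F_1\mathsf F_2\mathsf F_3\ d\tau_1ds_1d\tau_0ds_0 ,
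\end{equation}
restricted to $|s_4|\le\rho h^{-1/2}$. Here $y=h^{1/2}\sigma_0$, and $\mathfrak m\in C_c^\infty(\R^3)$ is independent of $h$.

\subsection{The outcome}

\begin{lem}\label{fold}
$|\mathsf F_1|*|\mathsf F_2|\lesssim\jb{\sigma_0}^\kappa\jb q^{5\kappa-1/2}\|N_1\|_Y\|N_2\|_Y$.
\end{lem}

\begin{proof}
Fix $(\tau_0,s_0)$. Integrating in $\tau_1$ and substituting $w=\psi(s_1)$ gives
\begin{equation}\label{foldint}
\iint(\jb{\sigma_1}\jb{\sigma_2})^{2\kappa-1}d\tau_1ds_1\lesssim\int\jb{q-w}^{4\kappa-1}\frac{dw}{\sqrt{|w|}}\lesssim\jb q^{4\kappa-1/2}.
\end{equation}
By \eqref{ident}, $\jb{s_1}+\jb{s_2}\lesssim\jb{\sigma_0}\jb q\jb{\sigma_1}\jb{\sigma_2}$. Apply H\"older's inequality with exponents $p$, $p$ and $p/(p-2)$. As the integrand on the left of \eqref{foldint} is at most $1$, we obtain
$$|\mathsf F_1|*|\mathsf F_2|\lesssim(\jb{\sigma_0}\jb q)^{4/p}\jb q^{(4\kappa-1/2)(1-2/p)}\|N_1\|_Y\|N_2\|_Y.$$
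This is enough once $p\ge5/\kappa$.
\end{proof}

\subsection{The return}

\begin{prop}\label{return}
The maps $\mathcal T_h:Y^3\to Y$ are bounded uniformly in $h$, and converge strongly as $h\to0$. When the $N_i$ are Schwartz functions, the limit is given in physical space by
$$\mathfrak m(0)\,V_3(t,x)\int_0^\infty(V_1V_2)(t,x+\nu z)\,dz,\qquad \widetilde V_i=\lim_{h\to0}\mathsf F_i .$$
\end{prop}

\begin{proof}
Write $\mathfrak m$ as an absolutely convergent Fourier integral. The factors $e^{ih^{1/2}x_is_i}$ are isometries of $Y$ which tend strongly to the identity. So we may take $\mathfrak m=1$.

Write $\mathsf F_i=\jb{\sigma_i}^{\kappa-1}\jb{s_i}^{2/p}n_i$ for $i\le3$, and pair $\mathcal T_h$ with $\mathsf F_4=\jb{\sigma_4}^{-\kappa}\jb{s_4}^{-2/p}n_4$. Normalize so that $\|n_i\|_{L^p}\le1$ for $i\le3$ and $\|n_4\|_{L^{p'}}\le1$. Decompose each $n_i$ dyadically according to the size of $\jb{\sigma_i}+|s_i|$, and let $\Lambda$ be the largest of the four sizes. It suffices to bound the resulting form $\mathcal B$ by a negative power of $\Lambda$.

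\step{Step 1: removing the singularity.} Fix $\tau_1,\tau_2,\tau_3$. Restrict $s_1,s_2,s_3$ to intervals $I_1,I_2,I_3$ of length $1/\Lambda$, and $s_4$ to their sum. Call the restricted functions $g_1,\dots,g_4$. By \eqref{slopes}, the weights $\jb{\sigma_i}$ and $\jb{s_i}$ for $1\le i\le4$, as well as $|y|+1/\Lambda$, vary only by bounded factors on these intervals. As a function of $s_0$, $y$ satisfies $|y'|\sim1$ and $|y''|\lesssim h^{1/2}$. We claim that
\begin{equation}\label{cell}
\Big|\int\frac{g_1g_2g_3g_4}{h^{1/2}+iy}\,ds_1ds_2ds_3\Big|\lesssim\frac{\Lambda^{-1}}{|y|+\Lambda^{-1}}\|g_1\|_{L^2}\|g_2\|_{L^2}\|g_3\|_{L^p}\|g_4\|_{L^{p'}}.
\end{equation}

If $|y|\ge1/\Lambda$ on $I_1+I_2$, this follows from Young's inequality and $\|g_i\|_{L^1}\le\Lambda^{-1/2}\|g_i\|_{L^2}$ for $i=1,2$. Otherwise $y$ has a zero $\bar s$ within $O(1/\Lambda)$ of $I_1+I_2$, and
$$\frac1{h^{1/2}+iy}=\frac1{h^{1/2}+iy'(\bar s)(s_0-\bar s)}+O(h^{1/2}).$$
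The remainder is treated as before. The main term is a translate of a combination of a Poisson kernel and a conjugate Poisson kernel. By M.~Riesz's theorem, convolution with it is bounded on $L^p$, uniformly in $h$. Multiplying the kernel by $e^{ixs_0}$ does not change this bound. Finally, $g_1*g_2$ is a superposition of these characters, with total mass $\lesssim\|g_1\|_{L^2}\|g_2\|_{L^2}$. This proves \eqref{cell}.

Let $n_i^\sharp(\tau,s)$ be the $L^p$ mean of $|n_i(\tau,\cdot)|$ over $[s-3/\Lambda,s+3/\Lambda]$, with the $L^{p'}$ mean for $i=4$. These functions have the same norms as the $n_i$. Summing \eqref{cell} over the intervals and integrating in the $\tau_i$ gives
\begin{equation}\label{pos}
|\mathcal B|\lesssim\Lambda^{6/p}\int k\,n_1^\sharp n_2^\sharp n_3^\sharp n_4^\sharp,\qquad k=\frac{(\jb{\sigma_1}\jb{\sigma_2}\jb{\sigma_3})^{\kappa-1}\jb{\sigma_4}^{-\kappa}}{|y|+\Lambda^{-1}},
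\end{equation}
where $k$ is restricted to $\max_{1\le i\le4}(\jb{\sigma_i}+|s_i|)\sim\Lambda$.

\step{Step 2: the kernel.} We show that, for fixed $(\tau_4,s_4)$,
\begin{equation}\label{kL1}
\int k\,d\tau_1ds_1d\tau_0ds_0\lesssim\Lambda^{-\kappa/3}.
\end{equation}
Let $M=\max(\jb q,\jb{\sigma_1},\dots,\jb{\sigma_4})$. By \eqref{foldint},
\begin{equation}\label{kq}
\iint M^\kappa k\,d\tau_1ds_1\lesssim\frac{\jb q^{5\kappa-1/2}\jb{\sigma_3}^{2\kappa-1}}{|y|+\Lambda^{-1}}\lesssim\frac{\jb q^{-5/4}+\jb{\sigma_3}^{-5/4}}{|y|+\Lambda^{-1}} .
\end{equation}
By \eqref{slopes}, both $(q,y)$ and $(\sigma_3,y)$ can replace $(\tau_0,s_0)$ as coordinates, with Jacobian $\sim1$. Since $|y|\lesssim\Lambda^2$, the integral of \eqref{kq} is $O(\log(2+\Lambda))$. This settles bounded $\Lambda$, and the region $M\ge\Lambda^{1/2}$.

Now let $\Lambda$ be large and $M<\Lambda^{1/2}$. By \eqref{ident}, both $s_1$ and $s_4$ lie within $O(\Lambda^{1/4})$ of $s_*(s_0)$. So $s_0$ lies in an interval of length $O(\Lambda^{1/4})$ determined by $s_4$. Moreover $|s_i|\lesssim|s_0|+\Lambda^{1/4}$ for all $i$, which forces $|s_0|\gtrsim\Lambda$. By \eqref{ident} again, $|y|\gtrsim\Lambda$. Integrating \eqref{kq} in $\tau_0$ and then in $s_0$ gives $O(\Lambda^{-3/4})$. This proves \eqref{kL1}.

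\step{Step 3: H\"older's inequality.} In \eqref{pos}, each pair $(\tau_i,s_i)$, $1\le i\le4$, ranges over a set of measure $O(\Lambda^2)$, and $k\le\Lambda$. For fixed $(\tau_4,s_4)$,
$$\int k\,n_1^\sharp n_2^\sharp n_3^\sharp\lesssim\Lambda^{6/p}\|k\|_{L^1}^{1-3/p}\|k\|_{L^\infty}^{3/p}.$$
Also $\|n_4^\sharp\|_{L^1}\lesssim\Lambda^{2/p}$. Therefore $|\mathcal B|\lesssim\Lambda^{18/p-\kappa/3}$, which gives the uniform bound for large $p$.

\step{Step 4: the limit.} By the uniform bound, we may take $N_i\in C_c^\infty$. Then $\mathcal T_h$ is supported in a fixed compact set. The product $\mathsf F_1\mathsf F_2\mathsf F_3$ converges in $C_c^\infty$, and $y\to-\nu s_0$ smoothly on its support. Write
$$\frac1{h^{1/2}+iy}=\int_0^\infty e^{-z(h^{1/2}+iy)}\,dz.$$
Two integrations by parts in $s_0$ give a factor $\jb z^{-2}$, uniformly in $h$. So we may pass to the limit under the integral in $z$. The limiting factor $e^{i\nu zs_0}$ is translation by $\nu z$ in physical space. The formula extends to Schwartz functions by continuity.
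\end{proof}

\section{Resonances of Klein--Gordon systems}\label{app:KG}

\subsection{The hypothesis (H3)}

We use standard facts on semialgebraic functions \cite{BCR}. In particular, a positive nonincreasing semialgebraic function of $L\ge1$ is bounded below by $cL^{-A}$ for some $c,A>0$. For $a=\pm(\mathsf m^2+c^2\xi^2)^{1/2}$, the wave of slope $v\in(-c,c)$ is given by
\begin{equation}\label{param}
a=\frac{\pm\mathsf m\,c}{\sqrt{c^2-v^2}},\qquad \xi=\Xi(v)=\frac{\pm\mathsf m\,v}{c\sqrt{c^2-v^2}} .
\end{equation}

\begin{lem}\label{H3}
For \eqref{KG}, (H1) implies (H3)(b) and (H3)(c). Condition (H3)(a) holds if $|a(P_0)|\ne c_j|\xi_{P_0}|$ for all $j$ and all outcomes $P_0$.
\end{lem}

\begin{proof}
As $|\xi_2|\to\infty$ with $\xi_1$ convergent, the phase $\phi$ either diverges or tends to $a_k(\xi_1)-w\xi_1$. Here $w=\lim a_l'(\xi_2)$ is one of the numbers $\pm c_j$. This gives (a).

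The quantities $a_k(\xi_1)-w\xi_1$ and $a_k'(\xi_1)-w$ cannot both vanish, because $a-\xi a'=\mathsf m^2/a$. Hence the left side of (b) has a positive infimum on $\{\lambda\le L\}$ minus small discs around the resonances. This infimum is semialgebraic in $L$, which gives (b).

For (c), let $\Phi(\xi_1,\xi_2)$ be the cubic phase, and let $d>0$ be small. On a line parallel to the $\xi_i$ axis, the set $|\partial_i\Phi|\ge d$ consists of a bounded number of intervals. So the part of the set in (c) where $|\nabla\Phi|\ge d$ has measure $O(Lh/d)$.

Where $|\nabla\Phi|<d$, the three slopes $v_1,v_2,v_3$ agree up to $O(d)$. Passing to the variables $(v_1,v_2)$ costs a factor $L^6$. Given $v_1$, the slope $v_2$ lies in an interval of length $O(d)$. Either $v_1$ is within $d^{1/3}$ of some $\pm c_j$, or \eqref{param} gives
$$|(\Xi_k+\Xi_l+\Xi_n)(v_1)-\xi|\lesssim d^{1/2}.$$
The function $\Xi_k+\Xi_l+\Xi_n$ is not constant. Otherwise, by linear independence, the three speeds would be equal and the signed masses would add up to zero. By \eqref{param} there would then be a continuum of resonances, contrary to (H1). Being algebraic and nonconstant, this function has a derivative bounded below by a power of the distance to a finite set. So $v_1$ lies in a set of measure $O(d^\beta)$ for some $\beta>0$, uniformly in $\xi$.

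The total measure is $O(Lh/d+L^6d^{1+\beta})$. Choosing $d=h^{1/(2+\beta)}$ proves (c).
\end{proof}

\subsection{The two-speed system}

\begin{prop}
Consider \eqref{KG} with two components, masses equal to $1$, and speeds $1$ and $c$. For all but finitely many $c\in(0,1)$, the hypotheses (H1)--(H3) hold.
\end{prop}

\begin{proof}
\step{Step 1: the resonances.} Call a wave fast or slow according to its speed. After conjugating and rearranging, a time resonance reads $Z_1+Z_2=Z_0$, where $Z_i=(\tau_i,\xi_i)$ and $\tau_i>0$. Both dispersion relations are strictly subadditive, and the slow one lies below the fast one. So $Z_0$ is fast, and we may assume that $Z_1$ is slow.

By \eqref{param}, any wave with positive $\tau$ and the slope of $Z_0$ has $\tau\ge\tau_0$. So only $Z_1$ and $Z_2$ can have a common slope $v$. There are two types of resonance.
\begin{itemize}
\item[(I)] $Z_2$ is slow. Then $\xi_1=\xi_2=\pm\frac{\sqrt3}2(1-c^2)^{-1/2}$.
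\item[(II)] $Z_2$ is fast. Then $v^2/c^4-1=2(1-v^2/c^2)^{3/2}(1-v^2)^{-1/2}$.
\end{itemize}
In (II), the left side increases with $v^2$ and the right side decreases. There is exactly one root $v^2\in(c^4,c^2)$, and it is simple.

In both types the two sources have second derivatives of the same sign, so (H1) holds. The outcomes are fast, so (H3) follows from Lemma \ref{H3}. No source has frequency zero, so no source lies on both dispersion curves.

\step{Step 2: separation.} Call a wave \emph{special} if it is a source, an outcome, or has the slope of a source. These waves are analytic and algebraic functions of $c\in(0,1)$. If (H2) fails, then either two resonances share a wave, or $Z_0\pm Z$ lies on a dispersion curve for an outcome $Z_0$ and a special $Z$, other than through a return. Each such coincidence is the vanishing of an analytic algebraic function of $c$. It therefore suffices to exclude them for small $c$.

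Give a point the label $[k,n,\ell]\in\mathbb Z^3$ if, as $c\to0$,
$$\tau=k+\tfrac38c^2\ell+O(c^4),\qquad\xi=\tfrac{\sqrt3}2n+O(c^2).$$
In (II), $v/c^2=\pm\sqrt3+O(c^2)$. Up to conjugation and the reflection $\xi\mapsto-\xi$, the resonances are
$$\text{(I)}\quad[1,1,1]+[1,1,1]=[2,2,2],\qquad\text{(II)}\quad[1,2,4]+[1,0,0]=[2,2,4].$$
The fast wave with the slope of (I) has label $[1,0,0]$. The waves of distinct resonances have distinct labels, except for the fast source of (II) and its reflection. These two have opposite nonzero frequencies. So distinct resonances share no wave.

A labelled point with $k\ge0$ can stay on the slow curve only if $k=1$ and $\ell=n^2$. It can stay on the fast curve only if $4k^2=4+3n^2$, and then $k=1$ forces $n=\ell=0$. In particular, $k=0$, $3$ and $4$ are impossible.

By symmetry, take $Z_0=[2,2,\ell_0]$. The only case left is $Z_0-Z$ with $Z=[1,n,n^2]$, and it requires $n^2+(2-n)^2=\ell_0$. For (I) this gives $n=1$, which is the return. For (II) it gives $n=2$ or $n=0$. The first is a return. For $n=0$, the difference has label $[1,2,4]$, so it can only be slow. The waves $Z$ with $n=0$ to which (H2) refers for this outcome are its fast source, which gives the other return, and the reflection of that source. For the reflection, $Z_0-Z=(\tau_1,\xi_1+2\xi_2)$ with $\xi_1,\xi_2>0$, and this point is not on the slow curve. This proves (H2).
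\end{proof}

When $\mathcal Q=\mathcal Q(\varphi)$ and $P$ is a source of type (I), $\mu_P$ is a nonzero multiple of the product of two coefficients: that of $\varphi_2^2$ in the fast equation, and that of $\varphi_1\varphi_2$ in the slow one. Both are nonzero in \eqref{ex}. Also $(\varphi_1^2+\varphi_2^2,\,2\varphi_1\varphi_2)$ vanishes only at the origin of $\C^2$. So Theorem \ref{blow} applies to \eqref{ex}.

\end{document}
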